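\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\widetilde{\lambda}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\vc}{\coloneqq}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\re}{Re}
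\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\begin{document}

\title{Berezin--Li--Yau inequality for planar Laplacians\\ with arbitrary magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Dirichlet operator $H=(-i\partial-A)^2$ on a planar open set $\Omega$ of finite area, where $A$ is any locally square integrable potential with values in Hermitian $N\times N$ matrices, we prove that $\Tr(\Lambda-H)_+\leq N\abs{\Omega}\Lambda^2/8\pi$. This settles in dimension two the question of the Berezin--Li--Yau inequality for non-constant magnetic fields, and gives the optimal constant for Riesz means of every order. The inequality also holds on complex curves in $\C^n$, on simply connected minimal surfaces and on the hyperbolic plane. The proof bounds the trace by a simplex integral of Volterra type which can be computed exactly.
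\end{abstract}

\noindent{\it Keywords}: magnetic Laplacian; Riesz means; Berezin--Li--Yau inequality; Volterra series; divided differences

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\Omega\subset\R^2$ be an open set of finite area $\abs{\Omega}$, and let
\begin{align}
\label{def-H}
H\vc(-i\partial_1-A_1)^2+(-i\partial_2-A_2)^2
\end{align}
act on $L^2(\Omega,\C^N)$ with Dirichlet conditions. The $A_1,A_2$ are locally square integrable functions with values in Hermitian $N\times N$ matrices, and $N=1$ is the case of an ordinary magnetic field. Denote by $E_1\leq E_2\leq\cdots$ the eigenvalues of $H$. We look for the best constants $\rho_\sigma$, independent of $A$, $\Omega$ and $\Lambda>0$, in
\begin{align}
\label{Riesz}
\sum_j(\Lambda-E_j)_+^\sigma\leq\rho_\sigma\,\frac{N\abs{\Omega}}{4\pi(\sigma+1)}\,\Lambda^{\sigma+1},\qquad\sigma\geq0.
\end{align}
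Weyl's law forces $\rho_\sigma\geq1$. The order $\sigma=1$ is the important one in physics. By a Legendre transform, $\rho_1=1$ is equivalent to
\begin{align}
\label{LiYau}
E_1+\dots+E_k\geq\frac{2\pi k^2}{N\abs{\Omega}},\qquad k\in\N^*,
\end{align}
which says that no field can bring the energy of $k$ fermions below the value it has in the free Fermi gas of the same density.

For $A=0$, \eqref{LiYau} is the theorem of Berezin \cite{Berezin} and of Li and Yau \cite{LY}. Erd\H{o}s, Loss and Vougalter \cite{ELV} extended it to constant fields. Frank, Loss and Weidl \cite{FLW} then showed that, already for constant fields, the constant in \eqref{Riesz} exceeds $1$ when $\sigma<1$. For arbitrary fields, the constant $1$ is known when $\sigma\geq3/2$ from the Lieb--Thirring inequalities of Laptev and Weidl \cite{LW}. This yields the constant $\tfrac12(5/3)^{3/2}\simeq1.076$ at $\sigma=1$, see \cite{Frank}. The range $1\leq\sigma<3/2$ has, as far as we know, remained open for non-constant fields since \cite{ELV}. Partial results can be found in \cite{FH} for an Aharonov--Bohm flux and in \cite{BEKW} for some radial fields.

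We prove here that $\rho_1=1$, and this determines $\rho_\sigma$ for all $\sigma\geq0$. The proof also works on some curved surfaces, where the result is of interest even for $A=0$. On minimal surfaces, Cheng and Yang \cite{CY} obtained \eqref{LiYau} with $4\pi/\sqrt6$ in place of $2\pi$ and conjectured the Euclidean constant. We get that constant for simply connected domains.

Let us explain where the difficulty lies. The proofs for zero or constant field go through
\begin{align*}
\Tr(\Lambda-H)_+\leq\int_\Omega dx\,(\Lambda-H_{\R^2})_+(x,x),
\end{align*}
where $H_{\R^2}$ is the operator on the whole plane and the integrand is explicit. For a general field one would like to bound the integrand by its value at $A=0$. Such a bound is true for the heat kernel, but Frank and Hansson \cite{FH} showed that it is false for $(\Lambda-H_{\R^2})_+$. The commutator method of Harrell and Stubbe \cite{HS} is insensitive to the field, but it gives the constant $1$ only for $\sigma\geq2$.

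We use instead a simplex integral like those of Iochum and Masson \cite{IM} for the heat coefficients of operators with non-scalar symbols (see also \cite{Lesch}). They view each term of the Volterra series as a universal function of commuting multiplication operators, applied to the noncommuting arguments. This function is an integral over a simplex, that is, a divided difference, so a question about operators becomes a question about a function of a few real variables. We need only the one-dimensional simplex, but with an arbitrary function $\phi$ in place of the exponential:
\begin{align}
\label{def-I}
I_\phi(r_0,r_1)\vc\int_0^1ds\,\phi\big((1-s)r_0+sr_1\big).
\end{align}
We write $H=\tfrac12(P+\tP)$, where $P=Q^*Q$ and $\tP=QQ^*$ are the two components of the Pauli operator, factorized as in \cite{AC}. Then we let $r_0$ be the right multiplication by $P$ and $r_1$ the left multiplication by $\tP$. Applying $I_\phi$ to the identity and taking the trace defines a number $\TT(\phi)$. For $\phi(r)=e^{-tr}$, this is the Volterra term
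\begin{align*}
\int_0^1ds\,\Tr\big[e^{-st\tP}\,e^{-(1-s)tP}\big].
\end{align*}
For $\phi(r)=(\Lambda-r)_+$, the proof consists of the two steps
\begin{align}
\label{two-steps}
\Tr\phi(H)\leq\TT(\phi)=\frac{N\abs{\Omega}}{4\pi}\int_0^\infty dr\,\phi(r).
\end{align}
The first one is a noncommutative Hermite--Hadamard inequality. The second one is an exact identity, whose right-hand side does not involve the field.

The inequality in \eqref{two-steps} is proved in Section~\ref{sec-comparison}, and $\TT(\phi)$ is computed in Section~\ref{sec-computation}. In Section~\ref{sec-results}, we remove all regularity assumptions and obtain the main result, Theorem~\ref{main}, followed by its consequences. Section~\ref{sec-method} discusses why the method is sharp and what it does not give. In particular, dimensions $d\geq3$ are not settled here. One technical estimate is postponed to the appendix.

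%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison with a simplex integral}
\label{sec-comparison}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The operators}
\label{subsec-operators}

It costs nothing to replace the plane by a complex curve. Let $\Sigma$ be a Riemann surface and let $z=(z_1,\dots,z_n):\Sigma\to\C^n$ be a holomorphic immersion. In a local coordinate $w=x_1+ix_2$, the induced metric is
\begin{align}
\label{metric}
W\abs{dw}^2,\qquad W\vc\sum_{\mu=1}^n\abs{z_\mu'}^2>0.
\end{align}
The plane is the case $n=1$, $z_1=w$, $W=1$.

Let $\Omega\subset\Sigma$ be a non-empty open set with finite area $\abs{\Omega}$. Let $A=A_1dx_1+A_2dx_2$ be a locally square integrable $1$-form on $\Omega$ with values in Hermitian $N\times N$ matrices. With $d^2w\vc dx_1dx_2$, define
\begin{gather*}
\nabla_1\vc\partial_1-iA_1,\quad\nabla_2\vc\partial_2-iA_2,\quad
\nabla_w\vc\tfrac12(\nabla_1-i\nabla_2),\quad\nabla_{\bar w}\vc\tfrac12(\nabla_1+i\nabla_2),\\
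\HH_0\vc L^2(\Omega,\C^N;W\,d^2w),\qquad
\hh[\psi]\vc\int_\Omega d^2w\,\big(\abs{\nabla_1\psi}^2+\abs{\nabla_2\psi}^2\big).
\end{gather*}
The form $\hh$ does not depend on the choice of coordinates. It is closable on $C_c^\infty(\Omega,\C^N)$ because the formal adjoint of $\nabla$ is densely defined. We denote by $H$ the selfadjoint operator on $\HH_0$ associated with its closure. In the plane, this is \eqref{def-H}. Scalar products are antilinear in the first variable.

Until the end of Section~\ref{sec-computation}, and in the appendix, we assume that
\begin{align}
\label{Hyp}
\overline\Omega\text{ is compact with smooth boundary, and }A\text{ is smooth on }\overline\Omega.
\end{align}
Let $\HH_1$ be the Hilbert space of $\C^N$-valued $(0,1)$-forms $v\,d\bar w$ on $\Omega$, with squared norm $\int d^2w\,\abs{v}^2$. Define the operators from $\HH_0$ to $\HH_1$
\begin{align*}
Q\psi\vc2(\nabla_{\bar w}\psi)\,d\bar w,\qquad\eps_\mu\psi\vc\psi\,d\bar z_\mu,
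\end{align*}
where the domain of $Q$ is the Sobolev space $H_0^1(\Omega,\C^N)$. Their adjoints act by
\begin{align}
\label{adjoints}
Q^*(v\,d\bar w)=-2W^{-1}\nabla_wv,\qquad\eps_\mu^*(v\,d\bar w)=W^{-1}z_\mu'\,v,
\end{align}
with no boundary condition for $Q^*$. In the plane, $\eps_1$ is just the identification of $\HH_0$ with $\HH_1$.

\begin{lemma}
\label{lem-algebra}
We have

i) $\sum_\mu\eps_\mu^*\eps_\mu=1$ on $\HH_0$ and $\sum_\mu\eps_\mu\eps_\mu^*=1$ on $\HH_1$.

ii) $Qz_\mu=z_\mu Q$ and $Q\bar z_\mu=\bar z_\mu Q+2\eps_\mu$ on $H_0^1$.

iii) $\hh[\psi]=\tfrac12\norm{Q\psi}^2+\tfrac12\sum_\mu\norm{Q^*\eps_\mu\psi}^2$ for $\psi\in C_c^\infty(\Omega,\C^N)$.
\end{lemma}

\begin{proof}
Point i) follows from \eqref{metric} and \eqref{adjoints}, and ii) is the Leibniz rule.

iii) Since $\overline{z_\mu'}$ is antiholomorphic, $Q^*\eps_\mu\psi=-2W^{-1}\overline{z_\mu'}\,\nabla_w\psi$. Thus
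\begin{align*}
\sum_\mu\norm{Q^*\eps_\mu\psi}^2=4\int d^2w\,\abs{\nabla_w\psi}^2,\qquad
\norm{Q\psi}^2=4\int d^2w\,\abs{\nabla_{\bar w}\psi}^2,
\end{align*}
and we conclude with $\abs{\nabla_1\psi}^2+\abs{\nabla_2\psi}^2=2\abs{\nabla_w\psi}^2+2\abs{\nabla_{\bar w}\psi}^2$.
\end{proof}

\begin{lemma}
\label{lem-P}
The operator $Q$ is closed and injective, $P\vc Q^*Q$ has a compact resolvent, and
\begin{align}
\label{Weyl}
\lim_{t\downarrow0}\,t\Tr e^{-tP}=\frac{N\abs{\Omega}}{4\pi}.
\end{align}
\end{lemma}

\begin{proof}
After an integration by parts, $\norm{Q\psi}^2-\hh[\psi]$ is a term of order zero containing the curvature of $A$, so it is bounded by $C\norm{\psi}^2$. Hence the graph norm of $Q$ is equivalent to the norm of $H_0^1$. So $Q$ is closed, and $P$ is the Dirichlet realization of the Laplace type operator $-4W^{-1}\nabla_w\nabla_{\bar w}$. Its resolvent is compact, and \eqref{Weyl} is the leading term of its heat-trace asymptotics \cite{Gilkey}.

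The space $\Ker Q$ is finite dimensional, and it is stable under multiplication by $z_\mu$ by Lemma~\ref{lem-algebra}~ii). Therefore, for each $\mu$, there is a non-zero polynomial $p_\mu$ such that $p_\mu(z_\mu)\psi=0$ for all $\psi\in\Ker Q$. The common zeros of the $p_\mu(z_\mu)$ form a discrete subset of $\Sigma$, since $z$ is an immersion. Thus $\Ker Q=\{0\}$.
\end{proof}

Let $(e_i)_{i\geq1}$ be an orthonormal basis of $\HH_0$ with $Pe_i=\lambda_ie_i$ and $0<\lambda_1\leq\lambda_2\leq\cdots$. The vectors $f_j\vc\lambda_j^{-1/2}Qe_j$, $j\geq1$, form an orthonormal basis of the range of $Q$. We complete them by an orthonormal basis $(f_j)_{j\in J_0}$ of $\Ker Q^*$ and put $J\vc\N^*\sqcup J_0$. Then $(f_j)_{j\in J}$ is a basis of $\HH_1$ which diagonalizes $\tP\vc QQ^*$, with eigenvalues
\begin{align*}
\tl_j=\lambda_j\ \text{ for }j\geq1,\qquad\tl_j=0\ \text{ for }j\in J_0.
\end{align*}
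The set $J_0$ may be infinite, so $\tP$ need not have a compact resolvent.

All the noncommutativity is now contained in the weights
\begin{align}
\label{def-b}
b_{ij}\vc\sum_\mu\abs{\langle f_j,\eps_\mu e_i\rangle}^2,\qquad\kappa_i\vc\sum_{j\in J_0}b_{ij}.
\end{align}
By Lemma~\ref{lem-algebra}~i), they are doubly stochastic:
\begin{align}
\label{stochastic}
\sum_{j\in J}b_{ij}=1\ \text{ for each }i\geq1,\qquad\sum_{i\geq1}b_{ij}=1\ \text{ for each }j\in J.
\end{align}
For a Borel function $\phi:[0,\infty)\to[0,\infty)$, and with $I_\phi$ given by \eqref{def-I}, we define
\begin{align}
\label{def-T}
\TT(\phi)\vc\sum_{i\geq1}\sum_{j\in J}b_{ij}\,I_\phi(\lambda_i,\tl_j)\in[0,\infty].
\end{align}

\subsection{A Hermite--Hadamard inequality}

Fix $\Lambda>0$ and let $\phi_\Lambda(r)\vc(\Lambda-r)_+$. With $p=\Lambda-r_0$ and $q=\Lambda-r_1$, we have
\begin{align}
\label{I-explicit}
I_{\phi_\Lambda}(r_0,r_1)=\frac{(p_++q_+)^2}{2(\abs{p}+\abs{q})},
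\end{align}
where the quotient is $0$ if $p=q=0$. Indeed, both sides are equal to $\tfrac12(p+q)$ if $p,q\geq0$, to $p^2/\big(2(p-q)\big)$ if $p>0>q$, and to $0$ if $p,q\leq0$, and both are symmetric in $p$ and $q$. So $I_{\phi_\Lambda}$ is the maximum of a quadratic polynomial in one variable, which is the reason for the next result.

\begin{proposition}
\label{prop-HH}
For any orthonormal family $\psi_1,\dots,\psi_k$ of $\HH_0$ contained in $C_c^\infty(\Omega,\C^N)$,
\begin{align*}
\sum_{\ell=1}^k\big(\Lambda-\hh[\psi_\ell]\big)\leq\TT(\phi_\Lambda).
\end{align*}
\end{proposition}

\begin{proof}
Let $\gamma$ be the orthogonal projection onto the span of the $\psi_\ell$. We use the shortcuts
\begin{align*}
a^\mu_{ij}\vc\langle f_j,\eps_\mu e_i\rangle,\qquad
u^\mu_{ij}\vc\langle f_j,\eps_\mu\gamma e_i\rangle,\qquad
p_i\vc\Lambda-\lambda_i,\qquad q_j\vc\Lambda-\tl_j.
\end{align*}
By the Parseval identity, Lemma~\ref{lem-algebra}~i) and $\gamma^2=\gamma$, we get for each $i$ and each $j$
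\begin{align}
\sum_{\mu,j}\abs{u^\mu_{ij}}^2&=\norm{\gamma e_i}^2=\langle e_i,\gamma e_i\rangle=\sum_{\mu,j}\overline{a^\mu_{ij}}\,u^\mu_{ij},\label{marginal-1}\\
\sum_{\mu,i}\abs{u^\mu_{ij}}^2&=\sum_\mu\norm{\gamma\eps_\mu^*f_j}^2=\sum_\mu\langle\eps_\mu^*f_j,\gamma\eps_\mu^*f_j\rangle=\sum_{\mu,i}\overline{a^\mu_{ij}}\,u^\mu_{ij}.\label{marginal-2}
\end{align}
From now on we omit the indices, and all sums are over $\mu,i,j$. The first equalities in \eqref{marginal-1} and \eqref{marginal-2} give
\begin{align*}
\sum\abs{u}^2=k,\qquad
\sum\lambda\,\abs{u}^2=\sum_\ell\norm{Q\psi_\ell}^2,\qquad
\sum\tl\,\abs{u}^2=\sum_{\ell,\mu}\norm{Q^*\eps_\mu\psi_\ell}^2.
\end{align*}
In particular $\sum(\abs{p}+\abs{q})\abs{u}^2$ is finite. By Lemma~\ref{lem-algebra}~iii) and the identity $p=2p_+-\abs{p}$,
\begin{align}
\label{energy}
\sum_{\ell=1}^k\big(\Lambda-\hh[\psi_\ell]\big)=\tfrac12\sum(p+q)\abs{u}^2
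=\sum(p_++q_+)\abs{u}^2-\tfrac12\sum(\abs{p}+\abs{q})\abs{u}^2.
\end{align}
Since $p_+$ depends only on $i$ and $q_+$ only on $j$, we can apply \eqref{marginal-1} to the first of these weights and \eqref{marginal-2} to the second:
\begin{align*}
\sum(p_++q_+)\abs{u}^2\leq\sum(p_++q_+)\abs{a}\,\abs{u}.
\end{align*}
For each value of the indices, \eqref{I-explicit} and the arithmetic-geometric mean inequality yield
\begin{align*}
(p_++q_+)\abs{a}\,\abs{u}\leq\tfrac12(\abs{p}+\abs{q})\abs{u}^2+\abs{a}^2\,I_{\phi_\Lambda}(\lambda,\tl).
\end{align*}
We sum these inequalities between non-negative terms and insert the result in \eqref{energy}. The terms in $\abs{u}^2$ cancel, and what remains is $\TT(\phi_\Lambda)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\texorpdfstring{Computation of $\TT(\phi)$}{Computation of T(phi)}}
\label{sec-computation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

The weights $b_{ij}$ are unknown, but they are tied to the matrix elements of the coordinates,
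\begin{align*}
c_{ij}\vc\sum_\mu\abs{\langle e_j,\bar z_\mu e_i\rangle}^2,\qquad i,j\geq1.
\end{align*}
Point ii) below is the Thomas--Reiche--Kuhn sum rule, whose use for eigenvalue bounds goes back to \cite{HS}.

\begin{lemma}
\label{lem-sumrules}
For $i,j\geq1$, we have

i) $(\lambda_j-\lambda_i)^2\,c_{ij}=4\lambda_j\,b_{ij}$.

ii) $\sum_{j\geq1}(\lambda_j-\lambda_i)(c_{ij}+c_{ji})=4$.

iii) $\sum_{j\geq1}(\lambda_j+\lambda_i)(c_{ij}+c_{ji})\leq C(1+\lambda_i)$, with $C$ independent of $i$.
\end{lemma}

\begin{proof}
We fix $\mu$ and write $z,\eps$ for $z_\mu,\eps_\mu$. Multiplications by $z$ and $\bar z$ preserve $H_0^1$, and $\langle Qe_i,Q\psi\rangle=\lambda_i\langle e_i,\psi\rangle$ for $\psi\in H_0^1$.

i) By Lemma~\ref{lem-algebra}~ii),
\begin{align*}
\lambda_j\langle e_j,\bar ze_i\rangle=\langle Qe_j,Q\bar ze_i\rangle
=\langle Qze_j,Qe_i\rangle+2\langle Qe_j,\eps e_i\rangle
=\lambda_i\langle e_j,\bar ze_i\rangle+2\lambda_j^{1/2}\langle f_j,\eps e_i\rangle.
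\end{align*}
It remains to isolate the last term, take the squared modulus and sum over $\mu$.

ii) By the Parseval identity, the contribution of $\mu$ to the sum is
\begin{align*}
\norm{Q\bar ze_i}^2+\norm{Qze_i}^2-2\lambda_i\norm{ze_i}^2.
\end{align*}
Lemma~\ref{lem-algebra}~ii) gives
\begin{align*}
\norm{Q\bar ze_i}^2&=\norm{zQe_i}^2+4\re\langle\bar zQe_i,\eps e_i\rangle+4\norm{\eps e_i}^2,\\
\norm{Qze_i}^2&=\norm{zQe_i}^2,\\
\lambda_i\norm{ze_i}^2&=\re\langle Qe_i,Qz\bar ze_i\rangle=\norm{zQe_i}^2+2\re\langle\bar zQe_i,\eps e_i\rangle.
\end{align*}
So this contribution is $4\norm{\eps_\mu e_i}^2$, and the sum over $\mu$ is $4$.

iii) Since $z$ is bounded on $\Omega$, each of the three quantities just computed is at most $C(1+\lambda_i)$.
\end{proof}

For $t>0$, let $F_t(r)\vc e^{-tr}$ and $L(t)\vc\TT(F_t)$.

\begin{lemma}
\label{lem-Volterra}
For any $t>0$,
\begin{align}
\label{Volterra}
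\Tr e^{-tP}=t\sum_{i\geq1}\sum_{j\in J}b_{ij}\,\tl_j\,I_{F_t}(\lambda_i,\tl_j).
\end{align}
\end{lemma}

\begin{proof}
Multiply Lemma~\ref{lem-sumrules}~ii) by $e^{-t\lambda_i}$ and sum over $i$. The double series converges absolutely by iii), so we may exchange $i$ and $j$ in the terms containing $c_{ji}$:
\begin{align*}
4\Tr e^{-tP}=\sum_{i,j\geq1}c_{ij}\,(\lambda_j-\lambda_i)\big(e^{-t\lambda_i}-e^{-t\lambda_j}\big)
=t\sum_{i,j\geq1}c_{ij}\,(\lambda_j-\lambda_i)^2\,I_{F_t}(\lambda_i,\lambda_j).
\end{align*}
The result follows from i), since the indices $j\in J_0$ do not contribute to \eqref{Volterra}.
\end{proof}

\begin{remark}
\label{rem-Volterra}
For $\alpha\in\C^n$, the operator $Q_\alpha\vc Q+\sum_\mu\alpha_\mu\eps_\mu$ is conjugate to $Q$ by the unitary function $\exp\frac12\sum_\mu(\alpha_\mu\bar z_\mu-\bar\alpha_\mu z_\mu)$. So $\Tr e^{-tQ_\alpha^*Q_\alpha}$ does not depend on $\alpha$. Formula \eqref{Volterra} says that the coefficients of $\abs{\alpha_\mu}^2$ in its Volterra series add up to zero.
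\end{remark}

To control the modes $j\in J_0$, we use the estimate
\begin{align}
\label{zero-modes}
\sum_{i\geq1}\kappa_i/\lambda_i<\infty,
\end{align}
which is proved in the appendix. No uniformity in $A$ is needed there.

\begin{proposition}
\label{prop-T}
There is a constant $c\leq N\abs{\Omega}/4\pi$ such that, for any Borel function $\phi\geq0$,
\begin{align*}
\TT(\phi)=c\int_0^\infty dr\,\phi(r).
\end{align*}
\end{proposition}

\begin{proof}
By \eqref{def-I} and \eqref{def-T}, $\TT(\phi)=\int\phi\,dm$ for a positive measure $m$ on $[0,\infty)$, and $L$ is the Laplace transform of $m$.

We first bound $L$. The convexity of $F_t$ gives $I_{F_t}(r_0,r_1)\leq\tfrac12(e^{-tr_0}+e^{-tr_1})$. We use this bound for $j\geq1$, together with \eqref{stochastic}. For $j\in J_0$, we use the exact value $I_{F_t}(r_0,0)=(1-e^{-tr_0})/(tr_0)$. This yields
\begin{align*}
tL(t)\leq t\Tr e^{-tP}+\sum_{i\geq1}\frac{\kappa_i}{\lambda_i}\,\big(1-e^{-t\lambda_i}\big).
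\end{align*}
By \eqref{zero-modes}, the last series converges, and it tends to $0$ as $t\downarrow0$ by dominated convergence. Thus $L(t)$ is finite for all $t>0$ and, by \eqref{Weyl},
\begin{align}
\label{limsup}
\limsup_{t\downarrow0}\,tL(t)\leq\frac{N\abs{\Omega}}{4\pi}.
\end{align}

We now show that $tL(t)$ is constant. Let $G(r)\vc re^{-tr}$. Since $L$ is finite on $(0,\infty)$, the function $G'(r)=(1-tr)e^{-tr}=\partial_t(te^{-tr})$ is $m$-integrable and
\begin{align*}
\frac{d}{dt}\big[tL(t)\big]=\int G'\,dm=\sum_{i\geq1}\sum_{j\in J}b_{ij}\,I_{G'}(\lambda_i,\tl_j).
\end{align*}
The function $I_{G'}$ is the divided difference of $G$, so the Leibniz rule gives
\begin{align*}
I_{G'}(r_0,r_1)=e^{-tr_0}-t\,r_1\,I_{F_t}(r_0,r_1).
\end{align*}
By \eqref{stochastic}, the first term contributes $\Tr e^{-tP}$. By Lemma~\ref{lem-Volterra}, the second one contributes $-\Tr e^{-tP}$.

Hence $L(t)=c/t$, where $c\leq N\abs{\Omega}/4\pi$ by \eqref{limsup}. A positive measure is determined by its Laplace transform, so $dm=c\,dr$.
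\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Eigenvalue bounds for an arbitrary field}
\label{sec-results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now drop the hypothesis \eqref{Hyp}.

\subsection{Main results}

\begin{theorem}
\label{main}
Let $\Omega$ be an open set of finite area in the Euclidean plane or, more generally, in a Riemann surface with the metric induced by a holomorphic immersion into $\C^n$. Let $A$ be a locally square integrable $1$-form on $\Omega$ with values in Hermitian $N\times N$ matrices. Then the Dirichlet operator $H$ has a discrete spectrum $E_1\leq E_2\leq\cdots$, and the following holds.

i) For any $\Lambda>0$,
\begin{align}
\label{Berezin}
\sum_j(\Lambda-E_j)_+\leq\frac{N\abs{\Omega}}{8\pi}\,\Lambda^2.
\end{align}

ii) For any $k\in\N^*$,
\begin{align}
\label{LiYau-2}
\sum_{j=1}^kE_j\geq\frac{2\pi k^2}{N\abs{\Omega}}.
\end{align}

iii) For any convex function $\phi:(0,\infty)\to[0,\infty)$ tending to $0$ at infinity,
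\begin{align}
\label{convex}
\Tr\phi(H)\leq\frac{N\abs{\Omega}}{4\pi}\int_0^\infty dr\,\phi(r).
\end{align}
\end{theorem}

\begin{proof}
We claim that, for any orthonormal family $\psi_1,\dots,\psi_k$ in the form domain of $H$ and any $\Lambda>0$,
\begin{align}
\label{family}
k\Lambda-\sum_{\ell=1}^k\hh[\psi_\ell]\leq\frac{N\abs{\Omega}}{8\pi}\,\Lambda^2.
\end{align}
By density and Gram--Schmidt orthonormalization, we may assume that the $\psi_\ell$ belong to $C_c^\infty(\Omega,\C^N)$. Choose an open set $\Omega'$ with smooth boundary, which contains their supports and has a compact closure in $\Omega$. Choose also Hermitian $1$-forms $A^{(\nu)}$, smooth on $\overline{\Omega'}$, which converge to $A$ in $L^2(\Omega')$. The pair $(\Omega',A^{(\nu)})$ satisfies \eqref{Hyp}. So Propositions~\ref{prop-HH} and \ref{prop-T} give \eqref{family} for $A^{(\nu)}$, since $\int_0^\infty\phi_\Lambda=\Lambda^2/2$ and $\abs{\Omega'}\leq\abs{\Omega}$. The $\psi_\ell$ are bounded, so their energies for $A^{(\nu)}$ converge to $\hh[\psi_\ell]$. This proves the claim.

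If the $\psi_\ell$ lie in the spectral subspace of $H$ for $[0,\Lambda/2]$, then \eqref{family} gives $k\leq N\abs{\Omega}\Lambda/4\pi$. Thus the spectrum is discrete.

For i), apply \eqref{family} to the eigenfunctions with $E_j<\Lambda$. For ii), apply it to the first $k$ eigenfunctions with $\Lambda=4\pi k/(N\abs{\Omega})$. In particular $E_1>0$. For iii), write $\phi(r)=\int_0^\infty(\Lambda-r)_+\,\phi''(d\Lambda)$ for $r>0$, where $\phi''$ is a positive measure, and integrate \eqref{Berezin} against $\phi''$.
\end{proof}

\begin{remark}
Aharonov--Bohm potentials with finitely many poles are covered by the theorem, applied to $\Omega$ with the poles removed. The operator $H$ is then the Friedrichs extension, which is the one studied in \cite{FH}.
\end{remark}

\subsection{Riesz means of any order}

\begin{corollary}
\label{cor-Riesz}
The best constants in \eqref{Riesz}, over all planar open sets of finite area, all $N$ and all potentials $A$, are
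\begin{align*}
\rho_\sigma=1\quad\text{for }\sigma\geq1,\qquad
\rho_\sigma=2\Big(\frac{\sigma}{1+\sigma}\Big)^\sigma\quad\text{for }0\leq\sigma<1.
\end{align*}
For $\sigma=0$, the left-hand side of \eqref{Riesz} is the number of eigenvalues $E_j<\Lambda$, and $\rho_0=2$.
\end{corollary}

\begin{proof}
For $\sigma\geq1$, the inequality is \eqref{convex} for $\phi(r)=(\Lambda-r)_+^\sigma$. It is optimal by Weyl's law for $A=0$.

For $0\leq\sigma<1$, we follow the argument of \cite{FLW}. For any $\tau>0$, the weighted arithmetic-geometric mean inequality gives
\begin{align*}
(\Lambda-r)_+^\sigma\leq\sigma^\sigma(1-\sigma)^{1-\sigma}\,\tau^{\sigma-1}\,(\Lambda+\tau-r)_+.
\end{align*}
Using \eqref{Berezin} at $\Lambda+\tau$ with $\tau=\Lambda(1-\sigma)/(1+\sigma)$, we get \eqref{Riesz} with the stated constant. It is proved in \cite{FLW} that this constant cannot be lowered, even if one allows only $N=1$ and constant fields.
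\end{proof}

Thus a variable or non-abelian field never requires a larger constant than the constant abelian fields do.

\subsection{Minimal surfaces and the hyperbolic plane}

The operator $H$ is defined on any oriented Riemannian surface by the formulae of Section~\ref{subsec-operators}, written in isothermal coordinates.

\begin{corollary}
\label{cor-surfaces}
The conclusions of Theorem~\ref{main} hold for any $A$ when $\Omega$ is an open set of finite area in

i) a simply connected immersed minimal surface of $\R^n$, or

ii) the hyperbolic plane.
\end{corollary}

\begin{proof}
i) The components $X_\mu$ of the immersion are harmonic, so $X_\mu=\re\zeta_\mu$ with $\zeta_\mu$ holomorphic. If the metric is $W\abs{dw}^2$, then $\sum_\mu\abs{\zeta_\mu'}^2=\abs{\partial_1X}^2+\abs{\partial_2X}^2=2W$. Hence \eqref{metric} holds with $z_\mu=\zeta_\mu/\sqrt2$.

ii) We use Calabi's embedding \cite{Calabi} of the unit disc, given by $z_\mu\vc2w^\mu/\sqrt\mu$ for $\mu\geq1$. The functions $W_n\vc\sum_{\mu\leq n}\abs{z_\mu'}^2$ increase, locally uniformly, to the Poincar\'e density $W=4(1-\abs{w}^2)^{-2}$. The form $\hh$ does not depend on the conformal factor. Take a family $\psi_1,\dots,\psi_k\in C_c^\infty(\Omega,\C^N)$ which is orthonormal for $W$. Its Gram matrix for $W_n$ tends to the identity, and the area of $\Omega$ for $W_n$ is at most $\abs{\Omega}$. We orthonormalize the family for $W_n$, apply \eqref{family} and let $n\to\infty$. This gives \eqref{family} for $W$, and the end of the proof of Theorem~\ref{main} is unchanged.
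\end{proof}

For $A=0$, point i) is the inequality for sums of eigenvalues conjectured in \cite{CY}, in the case of simply connected surfaces. Point ii) for $A=0$ is not new, see \cite{Strichartz}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{About the method}
\label{sec-method}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{On the exact value of the Volterra term}

Assume \eqref{Hyp}. Propositions~\ref{prop-HH} and \ref{prop-T} give \eqref{convex} with $c$ in place of $N\abs{\Omega}/4\pi$, so $t\Tr e^{-tH}\leq c$. Since \eqref{Weyl} also holds for $H$, we get $c=N\abs{\Omega}/4\pi$, as announced in \eqref{two-steps}. In particular,
\begin{align*}
\sum_\mu\int_0^1ds\,\Tr\big[\eps_\mu^*\,e^{-st\tP}\,\eps_\mu\,e^{-(1-s)tP}\big]=\frac{N\abs{\Omega}}{4\pi t}\qquad\text{for all }t>0.
\end{align*}
This Volterra term is therefore equal to the leading term of the heat-trace asymptotics, with no correction coming from the field, the curvature or the boundary.

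On the interval $(0,\lambda_1)$, the density of $m$ is $\sum_i\kappa_i/\lambda_i$, so this sum is also equal to $N\abs{\Omega}/4\pi$. For a planar domain and $A=0$, this special case is the formula of Arazy, Fisher, Janson and Peetre \cite{AFJP} for the Hilbert--Schmidt norm of the Hankel operator with symbol $\bar z$. It is closely related to the Berger--Shaw inequality \cite{BS}. Proposition~\ref{prop-T} can be seen as an extension of that formula from energy zero to all energies.

\subsection{Case of a constant field}

The following picture, in which the boundary is ignored, shows why the method loses nothing. For $N=1$ and a constant field of strength $B$, one of the operators $P,\tP$ has the levels $2\ell B$, $\ell\in\N$, and the other one is its translate by $2B$. Each level has $B/2\pi$ states per unit area. The measure $m$ spreads the mass of a level uniformly over $[2\ell B,2(\ell+1)B]$, which gives the constant density $1/4\pi$. The Landau levels of $H$ are the midpoints of these intervals. So \eqref{two-steps} becomes the classical Hermite--Hadamard inequality
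\begin{align*}
\phi\big(\tfrac12(r_0+r_1)\big)\leq I_\phi(r_0,r_1)
\end{align*}
on each interval. For $\phi=\phi_\Lambda$, it is an equality whenever $\Lambda$ is a multiple of $2B$.

\subsection{On the hypotheses}

The functions $z_\mu$, and not only their differentials, must be single valued. On the flat cylinder $(0,1)\times\R/\delta\Z$ with $A=0$, we have $E_1=\pi^2$, which contradicts \eqref{LiYau-2} for small $\delta$. This is also why Corollary~\ref{cor-surfaces}~i) does not cover all minimal surfaces.

The dimension enters through Lemma~\ref{lem-algebra}~i), which uses the fact that $(0,1)$-forms have rank one. It allows $H$ to be the average of two operators with the same non-zero spectrum. We have no substitute for this in dimension $d\geq3$, and we do not settle the range $1\leq\sigma<3/2$ there.

\subsection{Application to the ideal Fermi gas}

At inverse temperature $\beta$ and chemical potential $\Lambda$, the pressure of non-interacting spinless fermions in $\Omega$ is $\abs{\Omega}^{-1}\Tr\phi(H)$, with $\phi(r)=\beta^{-1}\log(1+e^{-\beta(r-\Lambda)})$. This function is convex and tends to $0$ at infinity. By \eqref{convex}, for any container, any field and any temperature, the pressure is at most $\frac{N}{4\pi}\int_0^\infty\phi$. This is the pressure of the infinite gas without field. In this sense the two-dimensional ideal Fermi gas is diamagnetic with respect to all fields, and not only the constant ones of \cite{ELV}.

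%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

Separating a universal simplex integral from the noncommuting weights on which it acts turns the magnetic Berezin--Li--Yau problem into two facts about functions of two real variables. The first is that $I_{\phi_\Lambda}$ is the maximum of a quadratic polynomial, which bounds the Riesz mean by $\TT(\phi_\Lambda)$. The second is the Leibniz rule for divided differences, which together with a sum rule shows that $\TT$ does not depend on the field. This gives all the optimal constants in \eqref{Riesz} for arbitrary abelian or non-abelian fields in the plane. The corresponding question in dimension $d\geq3$ is left open, as is the case of minimal surfaces on which the conjugate coordinate functions have periods.

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Appendix: the zero modes}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lemma}
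Under the hypothesis \eqref{Hyp}, the series $\sum_i\kappa_i/\lambda_i$ converges.
\end{lemma}

\begin{proof}
Let $\delta(x)$ be the distance from $x\in\Omega$ to the boundary. The constants $C$ below may depend on $\Omega$, $A$ and $N$. By \eqref{def-b},
\begin{align}
\label{app-1}
\sum_{i\geq1}\frac{\kappa_i}{\lambda_i}=\sum_{j\in J_0}\sum_\mu\norm{P^{-1/2}\eps_\mu^*f_j}^2.
\end{align}
Since the boundary is smooth, Hardy's inequality $\norm{\delta^{-1}\psi}\leq C\norm{\psi}_{H^1}$ holds on $H_0^1$. Moreover $\norm{\psi}_{H^1}\leq C\norm{Q\psi}$, because the graph norm of $Q$ is equivalent to the norm of $H^1_0$ and $\lambda_1>0$. So $\delta^{-1}P^{-1/2}$ is bounded and, by duality,
\begin{align}
\label{app-2}
\norm{P^{-1/2}\psi}\leq C\norm{\delta\,\psi}\qquad\text{for all }\psi\in\HH_0.
\end{align}

Let $f=v\,d\bar w\in\Ker Q^*$, and denote by $\abs{f}^2\vc W^{-1}\abs{v}^2=\sum_\mu\abs{\eps_\mu^*f}^2$ its pointwise squared norm. By \eqref{adjoints}, $v$ solves the elliptic system
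\begin{align*}
\partial_wv=\tfrac i2(A_1-iA_2)\,v
\end{align*}
in the sense of distributions, so it is smooth in $\Omega$. Cover $\overline\Omega$ by finitely many charts. Each $x\in\Omega$ is then the center of a coordinate disc contained in $\Omega$, with a radius comparable to $\delta(x)$. After this disc is rescaled to the unit disc, the coefficients of the system are bounded in every $C^\ell$ norm, uniformly in $x$. The interior elliptic estimate therefore gives
\begin{align*}
\abs{f(x)}\leq C\,\delta(x)^{-1}\norm{f}.
\end{align*}
Thus each of the $N$ components of the evaluation at $x$ is a linear form on $\Ker Q^*$ of norm at most $C\delta(x)^{-1}$. Since $(f_j)_{j\in J_0}$ is an orthonormal basis of this space,
\begin{align}
\label{app-3}
\sum_{j\in J_0}\abs{f_j(x)}^2\leq C\,\delta(x)^{-2}.
\end{align}
Combining \eqref{app-1}, \eqref{app-2} and \eqref{app-3}, we get
\begin{align*}
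\sum_{i\geq1}\frac{\kappa_i}{\lambda_i}\leq C\int_\Omega W\,d^2w\;\delta^2\sum_{j\in J_0}\abs{f_j}^2\leq C\abs{\Omega}.
\end{align*}
\end{proof}

\end{document}
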